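# Symmetry without reflections: rigidity for Caffarelli–Kohn–Nirenberg equations and an anisotropic Gidas–Ni–Nirenberg theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimensions $d\ge5$ and for all $1<p\le d$, we classify the positive solutions of the critical $L^p$ Caffarelli–Kohn–Nirenberg equation up to and including the Felli–Schneider curve. No minimality, energy or decay is assumed. In the same range we prove the symmetry theorems of Gidas–Ni–Nirenberg and Serrin for every continuous nonlinearity. The method uses no reflections. It also proves these two theorems for the anisotropic Laplacian in every dimension.

## 1. Introduction

Sano [Sa] studies ground states at the logarithmic endpoint of the Caffarelli–Kohn–Nirenberg (CKN) family, where the weights defeat rearrangement and symmetry can break. She notes that even for power weights such questions had been studied mainly for $p=2$. We address the underlying question: for which weights is *every* positive solution of

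$$-\operatorname{div}\big(|x|^{\alpha(n-p)+p-d}\,|\nabla u|^{p-2}\nabla u\big)=|x|^{\alpha n-d}f(u),\qquad x\in\Omega\subset\mathbb R^d,\tag{1}$$

radial?

Here $\alpha>0$ and $1<p\le d<n$. Put $p'=p/(p-1)$ and $p^*=np/(n-p)$. For $f(u)=u^{p^*-1}$, equation (1) is the Euler–Lagrange equation of the CKN inequality. In the usual notation the weights are $|x|^{-ap}$ and $|x|^{-bp^*}$, with $a<b<a+1$ and $a<d/p-1$. The Felli–Schneider condition is

$$\alpha^2\le\frac{d-1}{n-1}.\tag{FS}$$

### Previous results

- If (FS) fails, CKN optimizers are not radial. This is due to Felli and Schneider [FS] for $p=2$, and to Caldiroli and Musina [CM] in general.
- For $p=2$, Dolbeault, Esteban and Loss [DEL] classified all positive finite-energy solutions of the critical equation under (FS). See [CP, LLW] on removing the energy assumption.
- For $1<p<d$, Fan, Li and Zhang [FLZ] recently proved that *optimizers* are radial under (FS). Their proof is by rearrangement and does not apply to other solutions.
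- For general solutions with $p\ne2$, the best result I know is that of Ciraolo and Corso [CC]. It treats finite-energy solutions of the critical equation in the smaller range $\alpha^2\le\frac{d-2}{n-2}$, under a further restriction on the parameters.
- For general $f$, the theorems of Gidas–Ni–Nirenberg [GNN], Serrin [Se] and Brock [Br] rely on Euclidean reflections. The isoperimetric method of Lions, Kesavan–Pacella and Serra avoids them, and was extended to anisotropic and weighted operators by Dipierro, Poggesi and Valdinoci [DPV]. It needs $f\ge0$. When $p$ is below the dimension, it also needs $f$ to be comparable to a nonincreasing function, which excludes $f(u)=u^s$.
- The anisotropic Serrin problem is solved for constant $f$ in [CS, WX].

### New results

We say that **(H)** holds if $1<p\le d<n$, (FS) holds, and one of the following is true:

1. $d\ge5$;
2. $d=4$ and $n\ge7$, or $d=3$ and $n\ge9$;
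3. $d\ge3$ and $\alpha^2\le\frac{d-2}{n-2}$.

**Theorem 1.** Assume (H). Every positive, locally bounded weak solution of (1) in $\mathbb R^d$ with $f(u)=u^{p^*-1}$ has the form
$$u(x)=\big(c_1+c_2|x|^{\alpha p'}\big)^{-(n-p)/p},\qquad c_1,c_2>0.$$

**Theorem 2.** Assume (H). Let $f\in C[0,\infty)$, and let $\Omega$ be a bounded domain with $0\notin\partial\Omega$. Let $u\in C(\overline\Omega)\cap C^1(\overline\Omega\setminus\{0\})$ be a positive weak solution of (1) with $u=0$ on $\partial\Omega$. Suppose that either

- (D) $\Omega$ is a ball centred at $0$, or
- (S) $|x|^{1-\alpha}|\nabla u|$ is constant on $\partial\Omega$.

Then $\Omega$ is a ball centred at $0$ and $u$ is radial.

For $d\ge5$ and $1<p<d$, the range of both theorems is optimal. Indeed, if (FS) fails, the CKN constant is attained and differs from the radial constant [CM, FLZ], so Theorem 1 fails. As $s\uparrow p^*$, the best $L^s$ constants on the ball, for all functions and for radial functions, converge to these two different constants. Hence Theorem 2 fails for $f(u)=u^{s-1}$ with $s$ close to $p^*$.

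Now let $H$ be a norm on $\mathbb R^d$ that is smooth off the origin, with $D^2(H^2)$ positive definite there. Let $H_0$ be the dual norm. A *Wulff ball* is a set $\{H_0(x-z)<\rho\}$.

**Theorem 3.** Let $d\ge2$, $1<p<\infty$ and $f\in C[0,\infty)$, and let $\Omega$ be a bounded domain. Let $u\in C^1(\overline\Omega)$ be a positive weak solution of
$$-\operatorname{div}\big(H(\nabla u)^{p-1}\nabla H(\nabla u)\big)=f(u)\tag{2}$$
with $u=0$ on $\partial\Omega$. Suppose that either

- (D) $\Omega$ is a Wulff ball, or
- (S) $H(\nabla u)$ is constant on $\partial\Omega$.

Then every component of every set $\{u>t\}$, $t\ge0$, is a Wulff ball.

If moreover $f\ge0$, or if $p\le2$ and $f$ is locally Lipschitz on $(0,\infty)$, then $u$ is a function of $H_0(x-z)$, where $z$ is the centre of $\Omega$.

To my knowledge, Theorems 2 and 3 are new even for $p=2$. Theorems 1 and 2 leave open $d=2$, and the range $\frac{d-2}{n-2}<\alpha^2\le\frac{d-1}{n-1}$ when $d=3$, $n<9$ or $d=4$, $n<7$. Logarithmic weights are not treated.

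### Method

We move each superlevel set of $u$ by the flux of its own torsion function, minus the dilation field. This preserves volume, so the first variation of the energy vanishes at a solution. We show that this variation is the boundary flux of an explicit function, and that the flux has a sign.

Gómez-Serrano, Park, Shi and Yao [GPSY] used this velocity field for the planar Euler equation. The function $\Theta^2$ below is Weinberger's $P$-function [We]. The corrections by divergences in §2 follow the tradition of [BV, DEL]; related multipliers are used for radial graphs in [FLZ].

We use standard regularity theory, and Lieberman's Harnack and $C^{1,\beta}$ estimates [L1, L2]. The latter apply to bounded solutions with bounded right-hand side, when the operator has growth $G'$ with $\xi G''(\xi)/G'(\xi)$ between two positive constants.

## 2. An inequality for torsion functions

We treat two settings together.

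**(C) The cone.** Put
$$r=|x|^\alpha/\alpha,\qquad g=|x|^{2\alpha-2}dx^2=dr^2+\alpha^2r^2g_{S^{d-1}},\qquad d\mu=r^{n-d}\,d\mathrm{vol}_g.$$
Gradients and inner products refer to $g$. Divergences, Sobolev spaces, and volume and surface integrals carry the weight $r^{n-d}$. With $H(\xi)=|\xi|$, equation (1) becomes (2). We call $0$ the vertex, and write $\nabla_\theta$ for the angular part of the gradient. We assume (H).

**(F) Normed space.** Here $\mu$ is Lebesgue measure, $n=d$ and $r=H_0(x)$. There is no vertex.

In both settings the dilation field $\mathbf x=r\partial_r$ satisfies $\nabla\mathbf x=I$ and $\operatorname{div}\mathbf x=n$. Write $B_\rho=\{r<\rho\}$ and $\mathcal A=\nabla(H^2/2)$.

The *torsion function* of a bounded open set $E$ is the function $w\in W_0^{1,2}(E)$, extended by zero, such that
$$\operatorname{div}X=n\ \text{ in }E,\qquad X:=-\mathcal A(\nabla w).$$
It is positive in $E$ and increases with $E$. For $E=B_\rho$ we have $w=(\rho^2-r^2)/2$ and $X=\mathbf x$. Uniform convexity of the energy gives
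$$\|\nabla(w_{E'}-w_E)\|_2^2\le C\|w_{E'}-w_E\|_1\qquad(E\subset E').\tag{3}$$

Suppose now that $\partial E$ is smooth and avoids the vertex. Then $w$ is smooth near $\partial E$, and $X\cdot\nu>0$ for the outer normal $\nu$. Put
$$A=D\mathcal A(\nabla w),\qquad \mathcal L=\operatorname{div}(A\nabla\,\cdot\,),\qquad \Theta=\big(H(\nabla w)^2+2w\big)^{1/2}.$$
In (C), $A=I$ and $\mathcal L=\Delta$. Define
$$Q=\frac{|\nabla_\theta w|^2}{r\Theta}\ \text{ in (C)},\qquad Q=|DX-I|\ \text{ in (F)}.$$

We consider Lagrangians $L=G\circ H+R$, where $G$ is smooth and convex with $G(0)=G'(0)=0$. In (F), $R$ is smooth and convex. In (C), $R=0$ and
$$0<\xi G''(\xi)\le(d-1)G'(\xi)\qquad(\xi>0).\tag{4}$$

**Proposition 4.** Let $\mathcal Lq=0$ in $E$, with smooth positive boundary values. Put
$$\Phi=q\,G(\Theta/q)+q\,R(\nabla w/q).$$
Then
$$\int_{\partial E}A\nabla\Phi\cdot\nu\ \ge\ c_0\int_E G'(\Theta/q)\,\frac{Q^2}{\Theta},$$
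where $c_0>0$ depends only on the setting.

### Proof in (F)

We have $w\in C^1(\overline E)\cap W^{2,2}(E)$. Its critical set is null, because $\operatorname{div}X=d$. The matrix $A$ is bounded and uniformly elliptic, and $\mathcal L(\partial_iw)=0$.

The matrix $K=DX-I=-AD^2w-I$ is traceless, and self-adjoint for the inner product given by $A^{-1}$. Since $X=-A\nabla w$, we get $A\nabla(\Theta^2/2)=KX$. Since $\operatorname{div}X$ is constant, $\operatorname{div}(KX)=\operatorname{tr}K^2$ in distributions. Tracelessness gives
$$|KX|^2_{A^{-1}}\le\tfrac{d-1}{d}\,(\operatorname{tr}K^2)\,H(\nabla w)^2.$$
Therefore
$$\Theta\,\mathcal L\Theta=\operatorname{tr}K^2-A\nabla\Theta\cdot\nabla\Theta\ge\tfrac1d\operatorname{tr}K^2\ge c_0Q^2.$$
Now $\Phi$ is a convex function of $(\Theta,\nabla w,q)$, and $\nabla w$ and $q$ are $\mathcal L$-harmonic. Hence $\mathcal L\Phi\ge G'(\Theta/q)\,\mathcal L\Theta$. Integrate over $E$. ∎

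### Proof in (C)

Under (FS) the weighted Ricci curvature can be negative, so $\Phi$ need not be subharmonic. We correct $\nabla\Phi$ by a field tangent to the level sets of $w$. Put
$$m=d-1,\qquad\delta=\frac{n-d}{n-1},\qquad\vartheta=\frac{(n-2)\alpha^2-(m-1)}{\delta},\qquad\lambda=\frac{\alpha(n-3)}{m+2}.$$
Condition (FS) gives $\vartheta\le\alpha^2(n-1)/m\le1$.

**Step 1: Bochner's formula.** Work where $\gamma=|\nabla w|\neq0$. Put
$$\nu=-\nabla w/\gamma,\qquad c=\nu\cdot\partial_r,\qquad\sigma=1-c^2=|\nabla_\theta w|^2/\gamma^2.$$
Write $\nabla\gamma=(1+\mathsf a)\nu+\mathsf b$ with $\mathsf b\perp\nu$. Write the shape operator of the level set $\Sigma$ of $w$ as
$$\frac cr\,I+\frac1{\alpha r}\,S,\qquad S=hI+\mathring S,\qquad\operatorname{tr}\mathring S=0.$$
The weighted Bochner formula reads
$$\tfrac12\Delta\gamma^2=|\nabla^2w|^2+(n-d)\frac{w_r^2}{r^2}+\Big(\frac{m-1}{\alpha^2}-(n-2)\Big)\frac{|\nabla_\theta w|^2}{r^2}.$$
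The eigenvalues of the tangential block of $-\nabla^2w$, together with $\gamma c/r$ counted with weight $n-d$, have sum $n-1-\mathsf a$. Splitting off their mean gives
$$\tfrac12\Delta\Theta^2=\frac n{n-1}\mathsf a^2+2|\mathsf b|^2+\frac{\gamma^2}{\alpha^2r^2}\Big(|\mathring S|^2+\delta(mh^2-\vartheta\sigma)\Big).$$

Let $\eta=\gamma^2/\Theta^2\le1$ and $\psi=G'(\Theta/q)$. Then $\nabla\Theta=\sqrt\eta\,(\mathsf a\nu+\mathsf b)$. By (4),
$$\Delta\Phi=\psi\Delta\Theta+qG''|\nabla(\Theta/q)|^2\ge\psi\Delta\Theta+\tfrac1m\psi\Theta|\nabla\log\psi|^2.$$
The tangential gradient of $\log(\psi\gamma/\Theta)$ is $(1-\eta)\mathsf b/\gamma+\nabla^\Sigma\log\psi$. Since $(1-\eta)^2+m\eta\le m$, its squared length is at most
$$m\Big(\frac{|\mathsf b|^2}{\gamma^2}+\frac{|\nabla\log\psi|^2}{m\eta}\Big).$$

Pass to the cylinder metric $\hat g=(\alpha r)^{-2}g$ on $\mathbb R\times S^m$. In this metric $\Sigma$ has shape operator $S$. Let $\zeta$ be the tangential $\hat g$-gradient of $\log(\psi\gamma/\Theta)$. The preceding formulas give
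$$\Delta\Phi\ge N\Big[\frac1\delta\Big(|\mathring S|^2+\frac{|\zeta|_{\hat g}^2}m\Big)+mh^2-\vartheta\sigma\Big],\qquad N=\frac{\delta\psi\gamma^2}{\alpha^2r^2\Theta}.\tag{5}$$

**Step 2: the correction.** All operations on $\Sigma$ now refer to $\hat g$. Let $T=\nabla^\Sigma\log|x|$ and $P=hI-\mathring S/(m-1)$. Then
$$|T|^2=\sigma,\qquad\nabla^\Sigma T=-cS,\qquad\nabla^\Sigma c=ST,\qquad\operatorname{div}_\Sigma P=cT.$$
The last identity is the Codazzi equation, because the tangential part of $\widehat{\mathrm{Ric}}(\hat\nu)$ is $-(m-1)cT$.

Let $V=\chi(c)PT+\Gamma(c)T$, where $\chi$ and $\Gamma$ are polynomials with $c\chi\ge0$, $|\chi|\le1$ and $\chi'\le\frac32$ on $[-1,1]$. Then
$$\operatorname{div}_\Sigma V=c\chi\Big(\sigma-mh^2+\frac{|\mathring S|^2}{m-1}\Big)+ST\cdot(\chi'PT+\Gamma'T)-mch\Gamma.$$
By the coarea formula, $N\,d\mu$ induces on $\Sigma$ a constant multiple of $r^{n-3}\psi\gamma/\Theta$ times the $\hat g$-area. Hence
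$$\operatorname{div}(NV)=N\big(\operatorname{div}_\Sigma V+(m+2)\lambda\,T\cdot V+\zeta\cdot V\big).$$
Adding (5), we obtain $\operatorname{div}(\nabla\Phi+NV)\ge N\mathcal J$, where $\mathcal J$ is the sum of the two brackets.

Write $T=\sqrt\sigma\,e$ with $|e|=1$, and $\mathring Se=(m-1)y\,e+v$ with $v\perp e$. Then
$$|\mathring S|^2\ge m(m-1)y^2+2|v|^2.$$
The terms of $\mathcal J$ containing $\zeta$ sum to at least $-\frac{m\delta}4|V|^2$. After this estimate, the coefficient of $|v|^2$ is at least
$$2-\frac3{2(m-1)}-\frac m{4(m-1)^2}\ge0.$$
With $\ell=h-y$ and $z=\lambda\sigma$, we are left with

$$\begin{aligned}\mathcal J\ge{}&m\Big(\frac{m-1}\delta+c\chi\Big)y^2+(1-c\chi)(mh^2-\sigma)+(1-\vartheta)\sigma\\&+\sigma(\ell+my)(\chi'\ell+\Gamma')-mch\Gamma\\&+(m+2)z(\chi\ell+\Gamma)-\frac{m\delta}4\sigma(\chi\ell+\Gamma)^2.\end{aligned}\tag{6}$$

We claim that $\mathcal J\ge c_0\sigma^2$ for a suitable choice of $\chi$ and $\Gamma$.

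**Step 3: the main choice.** Take $\chi=c$ and $\Gamma=\lambda(1-c^2)=z$. Using $(1-\vartheta)\sigma\ge(1-\vartheta)\sigma^2$, inequality (6) gives
$$\begin{aligned}\mathcal J\ge{}&\frac{m^2(n-2)}{n-d}y^2+3my(\sigma\ell-cz)-\frac{m\delta}4\sigma(c\ell+z)^2\\&+(m+1)\sigma\ell^2+(m+2)z^2-\vartheta\sigma^2.\end{aligned}$$
Minimize in $y$, and use the identity
$$(\sigma\ell-cz)^2+\sigma(c\ell+z)^2=\sigma\ell^2+z^2.$$
With $M=\max\big\{\frac{9(n-d)}{4(n-2)},\frac{m\delta}4\big\}\le m+1$, this yields
$$\mathcal J\ge\big((m+2-M)\lambda^2-\vartheta\big)\sigma^2.$$
The claim follows if $\vartheta\le0$, which is case 3 of (H). Since $\vartheta\le\alpha^2(n-1)/m$, it also follows if
$$(m+2-M)\,m\,(n-3)^2>(m+2)^2(n-1).\tag{7}$$

If $m\ge5$, then $M\le(m+2)\delta$, so $m+2-M\ge(m+2)m/(n-1)$. Now (7) follows from
$$\Big(\frac{m(n-3)}{n-1}\Big)^2\ge(m-2)^2>m+2.$$

If $m\le4$, then $M=\frac{9(n-d)}{4(n-2)}$, and (7) reads
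$$m\big((4m-1)n+m-7\big)\frac{(n-3)^2}{(n-1)(n-2)}>4(m+2)^2.$$
The left side increases with $n$. At $(m,n)=(2,9),(3,7),(4,6)$ it exceeds $74$, $116$, $156$ respectively. The right side equals $64$, $100$, $144$.

**Step 4: the remaining case.** Here $m=4$, $5<n<6$ and $\vartheta>0$. Thus $\delta<\frac15$ and $\alpha^2>3/(n-2)$, and
$$\frac1{2\lambda^2}\le\frac{6(n-2)}{(n-3)^2}\le\frac92-9\delta.$$
The second inequality is equivalent to $4(n-5)+3(n-5)^2\le8$.

Take $\chi=c(1+\sigma/2)$ and $\Gamma=z(1+\sigma)$. Then $\chi'=\frac32\sigma$ and $1-c\chi=\frac12\sigma(1+\sigma)$. Inequality (6) gives
$$\begin{aligned}\mathcal J\ge{}&\frac{12}\delta y^2+2\sigma(1+\sigma)h^2+\tfrac32\sigma^2(h+3y)(h-y)-5c\sigma zh-3c(4+5\sigma)zy\\&+(1+\sigma)\big(\tfrac32+9\delta\big)z^2-\delta\sigma\big(\chi(h-y)+(1+\sigma)z\big)^2.\end{aligned}$$
We have $(h+3y)(h-y)\ge-4y^2$. The last term is at least $-\frac45\sigma h^2-y^2-4\delta(1+\sigma)z^2$. Therefore
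$$\mathcal J\ge\frac{10}\delta y^2-3c(4+5\sigma)zy+\frac65\sigma h^2-5c\sigma zh+\Big(\frac32+5\delta\Big)z^2.$$
Since $(1-\sigma)(4+5\sigma)^2\le21.6$, the terms in $y$ sum to at least $-5\delta z^2$. Since $\sigma(1-\sigma)\le\frac14$, the terms in $h$ sum to at least $-\frac43z^2$. Hence $\mathcal J\ge z^2/6$, and the claim is proved.

**Step 5: integration.** The field $NV$ is a sum of smooth coefficients times functions of $\nabla w$ that are homogeneous of degree one or two and smooth off zero. It therefore extends by zero to a locally Lipschitz field across the critical set of $w$, which is null. It is tangent to $\partial E$.

Suppose the vertex lies in $E$. Near it, $q$ and $w+r^2/2$ are harmonic. In their expansions in spherical harmonics, the least positive exponent $s$ satisfies
$$s(s+n-2)=m/\alpha^2\ge n-1,$$
so $s\ge1$. Hence $\nabla w$, $\nabla q$ and $r\nabla^2w$ are bounded, and the flux of $\nabla\Phi+NV$ through $\partial B_\rho$ is $O(\rho^{n-2})$.

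Integrate $\operatorname{div}(\nabla\Phi+NV)\ge c_0N\sigma^2$ over $E\setminus B_\rho$, let $\rho\to0$, and use $\gamma\le\Theta$. ∎

## 3. Moving the level sets

In this section $u$ is a positive continuous weak solution of (2), and the sets $\{u\ge t\}$, $t>0$, are compact in its domain. Fix $\tau>0$.

**Lemma 5.** There are smooth Lagrangians $L_k=G_k\circ H+R_k$ as in §2, and continuous functions $u_k$ on a neighbourhood of $\{u\ge\tau/2\}$, with the following properties.

- $G_k'(\xi)\to\xi^{p-1}$ locally uniformly, $R_k(0)=0$, and $\sup|R_k'|\to0$.
- $u_k\to u$ uniformly, and in $C^1$ away from the vertex.
- Off the vertex, $u_k$ is a smooth Morse function, and $r|\nabla u_k|\le C$.
- $F_k:=-\operatorname{div}L_k'(\nabla u_k)\to f(u)$ uniformly.
- In (C), $G_k'(\xi)\le C_k(1+\xi)^{p_0-1}$ for some $p_0\in(1,n-2)$.

*Proof.* In (C), fix $1<p_0<\min\{p,n-2\}$ and set
$$G_k'(\xi)=\xi\,(k^{-2}+\xi^2)^{(p-2)/2}(1+\xi^2/k^2)^{(p_0-p)/2}.$$
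Then $\xi G_k''/G_k'$ is a convex combination of $1$, $p-1$ and $p_0-1$. In particular (4) holds.

In (F), let $\omega$ be smooth and nondecreasing, equal to $0$ near $0$ and to $1$ on $[1,\infty)$. Set
$$G_k'(\xi)=\xi^{p-1}\omega(k\xi),\qquad R_k(\xi)=k^{-p}\big(\sqrt{1+k^2|\xi|^2}-1\big).$$
Then $D^2L_k\asymp(k^{-1}+|\xi|)^{p-2}I$, uniformly in $k$.

Choose a smooth open set $U\supset\{u\ge\tau/4\}$, compactly contained in the domain, whose boundary avoids the vertex. Choose smooth $f_k\to f(u)$ uniformly on $U$. Let $u_k$ minimize $\int_U(L_k(\nabla v)-f_kv)$ with boundary values $u$.

Barriers bound $u_k$ uniformly. By [L2], the $u_k$ are locally bounded in $C^{1,\beta}$ off the vertex. They are smooth there because the equations are nondegenerate. By Fatou's lemma, every limit minimizes the strictly convex functional $\int_U(H(\nabla v)^p/p-f(u)v)$ with boundary values $u$. So the limit is $u$.

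Near the vertex, comparison with the radial functions $\pm b$ defined by $G_k'(b')=Cr/n$ gives
$$\min_{\partial B_\rho}u_k-C\rho\le u_k\le\max_{\partial B_\rho}u_k+C\rho\quad\text{in }B_\rho.$$
This gives uniform convergence there. Together with Harnack's inequality on annuli, applied to $u_k-\liminf_{x\to0}u_k+\varepsilon$, it also gives continuity of $u_k$ at the vertex. The rescaled gradient estimate on annuli gives $r|\nabla u_k|\le C$.

Finally, Morse functions are dense in the Whitney fine $C^2$ topology on $U$ minus the vertex. A sufficiently small perturbation preserves all the other properties. ∎

For large $k$ and $t\ge\tau$, put $\Omega^k_t=\{u_k>t\}\cap\{u>\tau/2\}$. This set is compactly contained in $\{u>\tau/2\}$. Let $\Sigma_t$ be its boundary, $w_t$ its torsion function, and $X_t=-\mathcal A(\nabla w_t)$.

Call $t$ *regular* if it is neither a critical value of $u_k$ nor its value at the vertex. The other values form a countable set with at most one accumulation point.

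For regular $t$, the derivative $q_t=-\partial_tw_t$ exists and solves
$$\mathcal Lq_t=0\ \text{ in }\Omega_t^k,\qquad q_t=|\nabla w_t|/|\nabla u_k|\ \text{ on }\Sigma_t.$$
Indeed, the difference quotients between two levels near $t$ solve uniformly elliptic linear equations whose coefficients converge a.e. to $A$. Near the boundary, the coefficients and boundary values converge smoothly. Energy and Schauder estimates then give convergence of the quotients, in $C^2$ near the boundary. In particular $X_t(x)$ is $C^1$ in $(x,t)$ up to $\Sigma_t$.

Let $\Phi_t$ be the function of Proposition 4 built from $w_t$, $q_t$ and $L_k$. Put
$$Y(x)=X_{u_k(x)}(x)-\mathbf x,\qquad\Psi_k=L_k'(\nabla u_k)\cdot\nabla u_k-L_k(\nabla u_k),$$
$$D_k(t)=\int_{\Sigma_t}A\nabla\Phi_t\cdot\nu\ \ge0,\qquad J_k(t)=\int_{\Sigma_t}\Psi_k\,Y\cdot\nu.$$
For Lipschitz $\phi$, the divergence theorem gives
$$\int_{\Sigma_t}X_t\cdot\nu=n\mu(\Omega_t^k),\qquad\int_{\Sigma_t}\phi\,Y\cdot\nu=\int_{\Omega^k_t}\nabla\phi\cdot(X_t-\mathbf x).\tag{8}$$

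**Proposition 6.** As $k\to\infty$,
$$\int_{2\tau}^\infty D_k\,dt\le\frac1\tau\int_\tau^{2\tau}J_k\,dt+o(1).$$

*Proof.* We drop the index $k$.

*The identity.* Differentiating $w_{u(x)}(x)=0$ gives $\nabla w=q\nabla u$ on $\Sigma_t$. Since $\partial_tX=A\nabla q$, on $\Sigma_t$ we have
$$\nabla_iY^j=-qA^{jl}\nabla_l(\nabla_iw/q)-\delta_i^j,\qquad\operatorname{div}Y=A\nabla u\cdot\nabla q.$$
On the right, derivatives are taken at fixed $t$. Hence, with $L$ and $L'$ evaluated at $\nabla u$,
$$\operatorname{div}\big((Y\cdot\nabla u)L'-LY\big)=-F\,Y\cdot\nabla u-A\nabla u\cdot\nabla\big(qL(\nabla w/q)\big)-L'\cdot\nabla u.$$
On $\Sigma_t$ we also have $\nabla\Theta=\nabla(H(\nabla w))+\nabla u/H(\nabla u)$ and $A\nabla u\cdot\nabla u=H(\nabla u)^2$. So the right side equals
$$-F\,Y\cdot\nabla u-A\nabla u\cdot\nabla\Phi_t-R'\cdot\nabla u.$$
Integrate over $\{t_1<u<t_2\}$, where $[t_1,t_2]$ consists of regular values. By (8), $\int_{\Sigma_t}Y\cdot\nu=0$. The coarea formula therefore gives
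$$J(t_1)-J(t_2)=\int_{t_1}^{t_2}\Big(D(t)+\int_{\Sigma_t}(F-f(t))\,Y\cdot\nu\Big)dt-\int_{\{t_1<u<t_2\}}R'\cdot\nabla u.\tag{9}$$

*The function $J$ extends continuously to all $t\ge\tau$.* As $s\downarrow t$, we have $w_s\to w_t$ because $\Omega_t=\bigcup_{s>t}\Omega_s$. As $s\uparrow t$, the limit of $w_s$ solves the torsion equation in $\Omega_t$ and vanishes a.e. outside. It belongs to $W_0^{1,2}(\Omega_t)$, because $\partial\Omega_t$ is smooth outside a countable compact set, which has zero capacity. So this limit is also $w_t$.

By (3), the last integral in (8) is therefore continuous in $t$. In (F), take $\phi=\Psi$.

In (C), we take for $\phi$ the function $\Psi$ cut off near the vertex, and estimate the omitted part. Let $\omega$ be a standard cutoff for $B_\rho\subset B_{2\rho}$. Uniformly in $t$,
$$\int_{\Sigma_t}\omega\,X\cdot\nu=\int_{\Omega_t}(n\omega+w\Delta\omega)\le C\rho^{n-2},$$
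$$\int_{\Sigma_t}\omega\,G'(|\nabla u|)=\int_{\Omega_t}(\omega F-L'\cdot\nabla\omega)\le C\rho^{n-p_0}.$$
Also $0\le\Psi\le Cr^{-p_0}$ and $r\Psi\le CG'(|\nabla u|)$. Summing over dyadic annuli gives
$$\int_{\Sigma_t\cap B_\rho}\Psi|Y\cdot\nu|\le C\rho^{n-2-p_0}\to0\qquad(\rho\to0).$$
This proves continuity.

*Conclusion.* Sum (9) over the intervals of regular values above $t_1\in[\tau,2\tau]$, noting that $J=0$ for large $t$. By (8) and the coarea formula, the error terms total at most
$$C\|F_k-f(u_k)\|_\infty\Big(1+\int r|\nabla u_k|\Big)+\sup|R_k'|\int|\nabla u_k|=o(1).$$
Average over $t_1$. ∎

We now let $\tau$ vary with $k$.

**Lemma 7.** Let $v$ be a nonnegative function whose superlevel sets $\Omega_t=\{v>t\}$, $t>0$, are bounded and open. Let $(u_k,L_k)$ be approximations as above, possibly of different solutions, with $\tau_k\to0$ and $G_k'(\xi)\to\xi^{p-1}$. Suppose that:

- whenever $0<\varepsilon<t$, we have $\Omega_{t+\varepsilon}\subset\Omega^k_t\subset\Omega_{t-\varepsilon}$ for large $k$;
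- $\int_ID_k\,dt\to0$ for every compact interval $I\subset(0,\infty)$.

Then in (C), $v$ is radial. In (F), for a.e. $t$, each component of $\Omega_t$ is a subset of full measure of a Wulff ball.

*Proof.* Let $w_t^k$ and $w_t$ be the torsion functions of $\Omega^k_t$ and $\Omega_t$. The monotone function $t\mapsto\int w_t$ has at most countably many jumps. At every other $t$, the inclusions and (3) give $w_t^k\to w_t$ in $W^{1,2}$.

Fix $I=[t_1,t_2]$ and a closed ball $\mathcal B\subset\Omega_{t_2}$ avoiding the vertex. For large $k$, comparison and interior estimates give $c_1\le\Theta\le C$ on $I\times\mathcal B$. They also bound $Q$ in $L^2(I\times\mathcal B)$.

Moreover $\int_Iq_t\,dt\le w^k_{t_1}\le C$. So the set $\{q>\Lambda\}$ has measure at most $C/\Lambda$ in $I\times\mathcal B$. Off this set, $G_k'(\Theta/q)\ge G_k'(c_1/\Lambda)$, which stays bounded away from zero.

Proposition 4 now shows that $Q\to0$ in measure, hence in $L^1(I\times\mathcal B)$. Countably many choices of $I$ and $\mathcal B$ show that, for a.e. $t$, the quantity $Q$ of $w_t$ vanishes in $\Omega_t$.

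In (C), the zero extension of $w_t$ then has no angular derivative. So $\Omega_t=\{w_t>0\}$ is rotation invariant up to a null set, and $v$ is radial.

In (F), on each component $E$ of $\Omega_t$ we have $X_t=x-z$ for some $z$. Thus $w_t=(\rho^2-H_0(x-z)^2)/2$ on $E$, and $E\subset W=\{H_0(x-z)<\rho\}$. Since $w_t1_E\in W^{1,2}(\mathbb R^d)$, we get $1_E\in W^{1,2}_{\rm loc}(W)$. Hence $|W\setminus E|=0$. ∎

## 4. Proofs of Theorems 2 and 3

In case (D) of Theorem 3, translate the centre to the origin. We first show, in both settings, that
$$\limsup_{\tau\to0}\ \limsup_{k\to\infty}\ \frac1\tau\int_\tau^{2\tau}J_k\,dt\le0.\tag{10}$$

Let $\Psi=H(\nabla u)^p/p'$ and fix $\varepsilon>0$. Choose a Lipschitz function $\tilde\Psi$ with $|\tilde\Psi-\Psi|\le\varepsilon^p/2$ near $\partial\Omega$. In case (S), take it constant. Put $\phi=(\tilde\Psi-\varepsilon^p/2)_+$. Near $\partial\Omega$,
$$0\le\Psi-\phi\le\min\{\Psi,\varepsilon^p\}\le\varepsilon H(\nabla u)^{p-1}.$$
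Split $\Psi_k=\phi+(\Psi-\phi)+(\Psi_k-\Psi)$ in the average of $J_k$.

- By (8), the contribution of $\phi$ is zero in case (S). In case (D) it tends to zero with $\tau$: the sets $\Omega^k_t$ exhaust the ball, so $X_t\to\mathbf x$ in $L^2$ by (3).
- By (8) and the coarea formula, as $k\to\infty$ the contribution of $\Psi-\phi$ is at most
$$C\varepsilon\Big(1+\frac1\tau\int_{\{\tau\le u\le2\tau\}}H(\nabla u)^p\Big)\le C\varepsilon\Big(1+\int_\Omega|f(u)|\Big).$$
For the last step, test (2) with $\min\{(u-\tau)_+,\tau\}$.
- The contribution of $\Psi_k-\Psi$ tends to zero as $k\to\infty$.

This proves (10). By Proposition 6, a diagonal sequence satisfies the hypotheses of Lemma 7 with $v=u$.

**Proof of Theorem 2.** By Lemma 7, $u$ is radial, so $\Omega$ is a centred ball or an annulus. The quantity $|u_r|^p/p'+\int_0^uf$ has derivative $-(n-1)|u_r|^p/r$. So it cannot take the same value at both ends of an annulus. This excludes annuli in case (S). ∎

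**Proof of Theorem 3.** Let $t\ge0$, and choose levels $t_j\downarrow t$ at which the conclusion of Lemma 7 holds. A component of $\{u>t\}$ is an increasing union of components $E_j$ of $\{u>t_j\}$. Each $E_j$ is dense in a Wulff ball, on which $u\ge t_j$ by continuity. So the component is an increasing union of Wulff balls, and is itself one.

For the second assertion, fix a maximum point of $u$. Let $W_t=\{H_0(x-z(t))<\rho(t)\}$ be the component of $\{u>t\}$ containing it. Let $O$ be the set of $t\in(0,\max u)$ such that $\nabla u$ vanishes nowhere on $\partial W_t$.

The set $O$ is open by the implicit function theorem. For $s>t$, every point of $\partial W_t$ is within $C(\rho(t)-\rho(s))$ of $\partial W_s$. So $O$ contains every point of differentiability of the monotone function $\rho$, and is dense.

On $O$, the support function $z\cdot\nu+\rho H(\nu)$ of $W_t$ has $t$-derivative $-1/|\nabla u|$. Thus $z$ and $\rho$ are $C^1$ on $O$, $\rho'<0$, and
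$$H(\nabla u)=\Big(-\rho'-\frac{z'\cdot\nu}{H(\nu)}\Big)^{-1}\quad\text{on }\partial W_t.$$
The Pucci–Serrin identity holds for $C^1$ solutions when the Lagrangian is strictly convex [DMS]. Applied to constant vector fields, it gives $\int_{\partial W_t}H(\nabla u)^p\,\nu=0$. Therefore
$$\int_{\partial W_t}\big(H(\nabla u)^p-|\rho'|^{-p}\big)\,z'\cdot\nu=0.$$
The integrand is positive wherever $z'\cdot\nu\neq0$. Hence $z'=0$ on $O$.

Let $(t_1,t_2)$ be a component of $O$. On the corresponding annulus $\rho_2<H_0(x-z)<\rho_1$ we have $u=U(H_0(x-z))$, with $U'<0$ and
$$\big(\rho^{d-1}|U'|^{p-1}\big)'=\rho^{d-1}f(U).\tag{11}$$
We have $U'(\rho_2)=0$. If $\rho_2=0$, this holds because $u\in C^1$. If $\rho_2>0$ and $U'(\rho_2)\ne0$, then the inner ball equals $W_{t_2}$ by the first assertion, and $t_2\in O$, which is impossible. By (11), $f(t_2)\ge0$.

Suppose $t_1>0$. Then $U'(\rho_1)=0$, because $t_1\notin O$. If $f\ge0$, this contradicts (11).

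In the other case, $p\le2$ and $f$ is locally Lipschitz, and (11) gives $f(t_1)\le0$. If $f(t_1)=0$, then near $\rho_1$
$$|U'|\le C(U-t_1)^{1/(p-1)}\le C(U-t_1).$$
Gronwall's lemma then makes $U$ constant there, which is false. So $f(t_1)<0$. By density, some component of $O$ has its right endpoint at or just below $t_1$, where $f<0$. This contradicts the sign of $f$ at right endpoints.

Thus every component of $O$ starts at $0$, so $O=(0,\max u)$. All the $W_t$ are concentric, and their union is $\Omega$. ∎

## 5. Proof of Theorem 1

We work in (C). Put $\kappa=(n-p)/p$ and $\underline u(\rho)=\min_{\partial B_\rho}u$. As in Lemma 5, $u$ is continuous at the vertex. By the minimum principle, $\underline u$ is nonincreasing.

**Step 1: a priori bounds.** We claim that
$$u\le Cr^{-\kappa},\qquad u\le C_0\,\underline u(r),\qquad|\nabla u|\le Cu/r.\tag{12}$$
The equation is invariant under $u\mapsto\rho^\kappa u(\rho\,\cdot)$, where the dilation acts on $r$. So the first bound amounts to a universal bound on $\{r=1\}$.

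If there were none, the doubling lemma [PQS] and rescaling would give a positive bounded solution of $-\Delta_pU=U^{p^*-1}$ in Euclidean $\mathbb R^d$. Since $n>d$, this exponent is subcritical, and no such solution exists [SZ].

The first bound gives $u^{p^*-1}\le Cr^{-p}u^{p-1}$. The other two then follow from Harnack's inequality and the gradient estimate on annuli.

Suppose that $\{\tau\le u\le2\tau\}\subset\{\rho/\Lambda\le r\le\rho\}$. On this set $|\nabla u|\le C\Lambda\tau/\rho$. Then (8), the coarea formula and Proposition 6 give
$$\limsup_{k\to\infty}\int_{2\tau}^\infty D_k\,dt\le C(\Lambda)\,(\rho^\kappa\tau)^p.\tag{13}$$

**Step 2: radial solutions.** The Pohozaev flux
$$\int_{\partial B_\rho}\Big[r\Big(|\nabla u|^{p-2}u_r^2-\frac{|\nabla u|^p}p+\frac{u^{p^*}}{p^*}\Big)+\kappa u|\nabla u|^{p-2}u_r\Big]$$
is independent of $\rho$, by [DMS]. It is $O(\rho^{n-p})$ as $\rho\to0$, so it vanishes.

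Consider any positive radial solution on $\{r>0\}$ with zero flux. Write it as $v^{-\kappa}$, and put $\xi=|v'|^{p-2}v'$. The equation and the vanishing of the flux give, respectively,
$$\xi'+\frac{n-1}r\xi=\frac{(n/p')|v'|^p+\kappa^{1-p}}v,\qquad\frac nr\xi=\frac{(n/p')|v'|^p+\kappa^{1-p}}v.$$
Hence $\xi'=\xi/r$ and $\xi>0$, so
$$v=c_1+c_2r^{p'},\qquad c_2>0.\tag{14}$$
It remains to prove that $u$ is radial.

**Step 3: the case $\liminf_{\rho\to\infty}\rho^\kappa\underline u(\rho)=0$.** Choose $\rho_j\to\infty$ with
$$\rho_j^\kappa\underline u(\rho_j)=\min_{1\le\rho\le\rho_j}\rho^\kappa\underline u(\rho)\to0.$$
Put $\tau_j=2C_0\underline u(\rho_j)$ and $\Lambda^\kappa=5C_0$. By (12), $u\le\tau_j/2$ outside $B_{\rho_j}$. Inside $B_{\rho_j/\Lambda}$ we have $u\ge\Lambda^\kappa\underline u(\rho_j)>2\tau_j$.

So (13) applies, and its right side tends to zero. By Lemma 7, applied to a diagonal sequence, $u$ is radial.

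**Step 4: the other case is impossible.** Otherwise $u\asymp r^{-\kappa}$ for $r\ge1$. Then (13) applies for every small $\tau$, with a right side bounded independently of $\tau$.

Take $2\tau_j=j^{-2j-1}$. For all large $k$, one of the $j$ intervals $[\theta/j,\,j\theta]$, with $\theta=j^{-2},j^{-4},\dots,j^{-2j}$, satisfies $\int D_k\,dt\le C/j$. For that $\theta$, put $\rho=\theta^{-1/\kappa}$ and rescale:
$$u\mapsto\rho^\kappa u(\rho\,\cdot),\qquad u_k\mapsto\rho^\kappa u_k(\rho\,\cdot),\qquad G_k\mapsto\rho^nG_k(\rho^{-n/p}\,\cdot).$$
This leaves $D_k\,dt$ invariant, and turns the interval into $[1/j,j]$. Choose $k=k(j)$ so large that, after rescaling, $u_k$ is within $1/j$ of $u$ and $G_k'$ is within $1/j$ of $\xi^{p-1}$ on $[0,j]$.

Along a subsequence, the rescaled solutions converge in $C^1_{\rm loc}(\{r>0\})$ to a solution $u_\infty\asymp r^{-\kappa}$ with zero Pohozaev flux. Set $u_\infty(0)=\infty$. Since $\underline u$ is nonincreasing, the inclusions required in Lemma 7 also hold near the vertex.

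Hence $u_\infty$ is radial. By (14), $u_\infty^{-1/\kappa}=c_1+c_2r^{p'}$, which is not comparable to $r$. This contradiction completes the proof. ∎
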